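\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}

\title[A Mergelyan theorem with derivatives]{A Mergelyan theorem for polynomials\\ and their derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which tuples of continuous functions on a non-separating planar compact set are uniform limits of $(p,p',\dots,p^{(k)})$ with $p$ a polynomial. As consequences, we prove a conjecture of E.~Bishop on arcs without rectifiable subarcs, and we show that polynomials are dense in $A^k(\Omega)$ for every Jordan domain $\Omega$.
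\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\C$ be a compact set with connected complement. Mergelyan's theorem \cite{Mergelyan} states that a continuous function on $K$ is a uniform limit of polynomials exactly when it is holomorphic in the interior of $K$. In 1958 E.~Bishop \cite{Bishop} asked what happens if the derivatives have to converge as well. Call a tuple $f=(f_0,\dots,f_k)$ of continuous functions on $K$ \emph{approximable} if there are polynomials $p_n$ such that $p_n^{(j)}\to f_j$ uniformly on $K$ for $0\le j\le k$. A necessary condition is that
\begin{equation}\label{path}
f_j(b)-f_j(a)=\int_\gamma f_{j+1}(w)\d w,\qquad 0\le j<k,
\end{equation}
for every rectifiable path $\gamma$ in $K$, where $a$ and $b$ are the initial and final points of $\gamma$. Bishop conjectured that every tuple is approximable if $K$ is an arc without rectifiable subarcs. He proved this under an additional Lipschitz-type hypothesis on the arc.

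The question has since appeared in two other forms. For perfect $K$, let $D^{(1)}(K)$ be the algebra of functions having a continuous complex derivative relative to $K$, normed by $\|f\|_K+\|f'\|_K$; see Dales--Davie \cite{DD}. Bland--Feinstein \cite{BF} proved that polynomials are dense in it for special classes of sets and asked about the general case; see also Dales--Feinstein \cite{DF}. For a Jordan domain $\Omega$, let $A^k(\Omega)$ be the space of holomorphic functions whose derivatives up to order $k$ extend continuously to $\overline\Omega$. Nestoridis--Zadik \cite{NZ} gave sufficient conditions for the density of polynomials in $A^\infty(\Omega)$, and further results on approximating all derivatives are in \cite{AKN,FGMN}. To our knowledge all three problems have remained open.

If the points of $K$ can be joined in $K$ by paths of bounded length, it is enough to approximate $f_k$ and integrate. In general this fails, because the error is integrated along arbitrarily long paths. The theory of $C^k$ approximation of Verdera \cite{Verdera}, surveyed in \cite{FFW}, does not apply either, since our data need not come from a smooth function on the plane.

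We show that for one derivative the obvious condition is the only one.

\begin{theorem}\label{thm:one}
Let $K\subset\C$ be a compact set with connected complement. A pair $(f_0,f_1)$ of continuous functions on $K$ is approximable if and only if it satisfies \eqref{path}.
\end{theorem}

For $k\ge2$ condition \eqref{path} is not sufficient, even on an arc; see Remark \ref{rem:example}. The problem still reduces to a one-dimensional one. By a \emph{tree in} an open set $V$ we mean a finite metric tree together with a continuous map $\gamma$ from it into $V$ that is a unit speed path on each edge. Rectifiable paths are special cases. A \emph{jet} on the tree consists of Lipschitz functions $u_0,\dots,u_{k-1}$ and a bounded measurable function $u_k$ such that
\[
u_j'=u_{j+1}\gamma'\quad\text{almost everywhere on each edge},\qquad 0\le j<k.
\]
Extend the $f_j$ to bounded continuous functions on $\C$. We say that $f$ is \emph{$\eta$-integrable} on the tree if some jet satisfies $|u_j-f_j\circ\gamma|\le\eta$ for $0\le j\le k$.

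\begin{theorem}\label{thm:main}
Let $K\subset\C$ be a compact set with connected complement and let $k\ge1$. A tuple $(f_0,\dots,f_k)$ is approximable if and only if for every $\eta>0$ it is $\eta$-integrable on all trees in some neighbourhood of $K$. If $K$ is a locally connected continuum, then trees can be replaced by paths.
\end{theorem}

The method comes from the work of Nandi--Rajala--Schultz \cite{NRS} on density in homogeneous Sobolev spaces. They cut the boundary layer of a simply connected domain into pieces and replace the function on each piece by a polynomial. The pieces may have any shape, because polynomials are only compared across short connections and are then glued by a partition of unity. We follow this scheme, with two changes forced by holomorphy. The cutting is done at all scales, by hyperbolic geodesics that halve the area, so that the short connections have summable lengths. The partition is holomorphic, and it is applied to the $k$th derivative instead of the function.

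The step involving a single geodesic (Lemma \ref{lma:line}) is closely related to the theorem of Smith--Stolyarov--Volberg \cite{SSV} on the integration operator on $H^\infty$. The telescoping products in Lemma \ref{lma:partition} are in the spirit of the interpolation formula of Jones \cite{Jones}.

The three problems above are settled by the following corollaries. A real-variable counterpart of the first one is due to Frerick--Loosveldt--Wengenroth \cite{FLW}.

\begin{corollary}\label{cor:D}
Let $K$ be a perfect compact set with connected complement. Then polynomials are dense in $D^{(1)}(K)$.
\end{corollary}

\begin{corollary}\label{cor:Bishop}
Let $K$ be an arc, or more generally a locally connected continuum with connected complement, that contains no rectifiable arc. Then for every $k$ all tuples $(f_0,\dots,f_k)$ of continuous functions on $K$ are approximable.
\end{corollary}

\begin{corollary}\label{cor:Jordan}
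Let $\Omega$ be a Jordan domain. Then polynomials are dense in $A^k(\Omega)$ for every $k$, and hence in $A^\infty(\Omega)$.
\end{corollary}

We do not know whether local connectedness can be removed from Corollary \ref{cor:Bishop} when $k\ge2$. For $k=1$ it can, by Theorem \ref{thm:one}.

Section \ref{sec:preli} recalls the classical results that we need and treats one geodesic. Section \ref{sec:decomp} contains the decomposition of a simply connected domain and the associated holomorphic partition. The approximating functions are built in Section \ref{sec:approx}, where we prove the theorems and then the corollaries.

\section{Preliminaries}\label{sec:preli}

We write $\D$ for the unit disk, $\Hp$ for the upper half-plane, and $z=x+iy$ for points of $\Hp$. The length of a path is $\ell(\gamma)$, and $\rho_G$ is the inner distance in a domain $G$. The letter $C$ denotes constants depending only on $k$. After a dilation we may assume that $K\subset\D$, and all neighbourhoods of $K$ are taken inside $\D$.

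Besides Mergelyan's theorem we use the following facts. For \ref{F1} see \cite{Ransford}, and for \ref{F2}--\ref{F4} see \cite{Pom}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Hilbert, Runge.) The set $K$ has arbitrarily small open neighbourhoods whose components are simply connected. A holomorphic function on such a set is a locally uniform limit of polynomials, and the derivatives converge as well.
\item\label{F2} (Koebe.) If $\phi$ is conformal on $\Hp$, then $|\phi''(z)/\phi'(z)|\le C/y$. In particular, $|\phi'(x'+iy')|$ and $|\phi'(x+iy)|$ are comparable when $|x'-x|\le y$ and $y/3\le y'\le3y$.
\item\label{F3} (Gehring--Hayman.) In a simply connected domain $G\ne\C$, the hyperbolic geodesic from $w$ to $w'$ has Euclidean length at most $C\rho_G(w,w')$.
\item\label{F4} (Carath\'eodory, Rad\'o.) If $K$ is a locally connected continuum, the conformal map $\Psi\colon\{|\xi|>1\}\to\C\setminus K$ fixing $\infty$ extends continuously to $|\xi|=1$. The extension is injective if $K$ is a closed Jordan domain. If Jordan curves converge uniformly, as parametrized curves, to a Jordan curve, then the normalized conformal maps of $\D$ onto their inner domains converge uniformly on $\overline\D$.
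\item\label{F5} (Arzel\`a--Ascoli.) Let $\gamma_n$ be paths of bounded length in the $1/n$-neighbourhood of $K$. After reparametrization, a subsequence converges uniformly to a path in $K$ whose length is at most the lower limit of the lengths along the subsequence.
\end{enumerate}

\subsection{Approximating polynomials}

Let $\Pol$ be the space of polynomials in $\zeta$ of degree less than $k$, with the norm $\|P\|=\max_j|P^{(j)}(0)|$. This norm is comparable to $\max_j|P^{(j)}(w)|$, uniformly in $|w|\le1$. For such $w$, a tuple $f$ and a function $h$ holomorphic near $w$, put
\[
\kappa_w=\frac{(\zeta-w)^{k-1}}{(k-1)!},\qquad
F_w=\sum_{j<k}f_j(w)\frac{(\zeta-w)^j}{j!},\qquad
T_wh=\sum_{j<k}h^{(j)}(w)\frac{(\zeta-w)^j}{j!}.
\]
Then $\|\kappa_w\|+\|\partial_w\kappa_w\|\le C$ and $\partial_wT_wh=h^{(k)}(w)\kappa_w$. Thus, if $h$ is holomorphic in $G\subset\D$,
\begin{equation}\label{eq:TLip}
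\|T_wh-T_{w'}h\|\le C\rho_G(w,w')\sup_G|h^{(k)}|.
\end{equation}
By \ref{F1}, a tuple is approximable as soon as for every $\epsilon>0$ we find $h$, holomorphic in a neighbourhood of $K$, with
\begin{equation}\label{eq:goal}
\|T_wh-F_w\|+|h^{(k)}(w)-f_k(w)|\le C\epsilon\qquad\text{for all }w\in K.
\end{equation}

To a jet $(u_j)$ we attach the $\Pol$-valued function $P=\sum_{j<k}u_j(\zeta-\gamma)^j/j!$. The equations defining a jet are equivalent to
\begin{equation}\label{eq:ode}
P'=u_k\,\kappa_\gamma\,\gamma',
\end{equation}
and $u_j$ is recovered as the $j$th $\zeta$-derivative of $P$ at $\zeta=\gamma$. Suppose that $f$ is $\eta$-integrable on a path $\gamma$ from $w$ to $w'$, that $|f_k|\le\epsilon$ on $\gamma$, and that $\eta\le\epsilon$. Then the corresponding jet satisfies $|u_k|\le2\epsilon$ and $\|P-F_\gamma\|\le C\eta$, so that
\begin{equation}\label{eq:FLip}
\|F_w-F_{w'}\|\le C\epsilon\,\ell(\gamma)+C\eta.
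\end{equation}

The derivatives of a polynomial form a jet on every tree. This proves the necessity in Theorem \ref{thm:main}. It also shows that $\eta$-integrability is unaffected by subtracting $(Q,\dots,Q^{(k)})$ from $f$, for any polynomial $Q$. The same is true of approximability and of \eqref{path}.

If $f$ is $\eta$-integrable on all segments in $K$ for every $\eta$, then \eqref{path} holds on these segments. In that case $f_{k-1}'=f_k$ in the interior of $K$, so $f_k$ is holomorphic there. By Mergelyan's theorem, for a given $\epsilon>0$ we may then assume that
\begin{equation}\label{eq:small}
|f_k|<\epsilon\quad\text{on }K.
\end{equation}

\subsection{One geodesic}

For $x\in\R$ let $L_x=\{x+iy:y>0\}$.

\begin{lemma}\label{lma:line}
There is an absolute constant $C_0\ge1$ with the following property. For every conformal map $\phi$ on $\Hp$ and every $x\in\R$, there is a linear operator $S\colon L^\infty(L_x)\to H^\infty(\Hp)$ of norm at most $C_0$ such that
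\[
\int_{e^m}^{e^{m+1}}(Sv-v)(x+iy)\,\phi'(x+iy)\d y=0\qquad\text{for all }m\in\Z.
\]
\end{lemma}

\begin{proof}
Write $z=x+ie^s$, so that $\Hp$ becomes the strip $|\operatorname{Im}s|<\pi/2$ and $L_x$ becomes $\R$. Let $W(s)=e^s\phi'(x+ie^s)$ and $W_m=W(m+\frac12)$. By \ref{F2} we have $|W'/W|\le C$ on $\R$, and hence $|W(s)/W_m-1|\le C|s-m-\frac12|$ on $[m,m+1]$.

For $A\ge1$ and $c\in\ell^\infty(\Z)$ define
\[
g_c(s)=\sqrt{A/\pi}\,\sum_{l\in\Z}c_l\,e^{-A(s-l-1/2)^2},\qquad
(Mc)_m=\frac1{W_m}\int_m^{m+1}g_cW\d s.
\]
The function $g_c$ is holomorphic in the strip and bounded there by $C(A)\|c\|_\infty$. In $(Mc)_m$ the term with $l=m$ equals $c_m(1+O(A^{-1/2}))$. The other terms contribute at most
\[
C\|c\|_\infty\sqrt A\int_{|s|>1/2}e^{-As^2}\d s.
\]
We can therefore fix an absolute constant $A$ for which $\|M-\mathrm{Id}\|\le\frac12$ on $\ell^\infty(\Z)$. Set $Sv=g_c$, where $c$ solves $(Mc)_m=W_m^{-1}\int_m^{m+1}vW\d s$ for all $m$.
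\end{proof}

\section{Decomposition of the domain}\label{sec:decomp}

Throughout this section $G\subset\D$ is a simply connected domain and $\phi\colon\Hp\to G$ is conformal. Let $\lambda_0$ be the measure on $\R$ given by
\[
\lambda_0(I)=\int_I\int_0^\infty|\phi'(x+iy)|^2\d y\d x.
\]
Its total mass is the area of $G$. Fix a non-atomic measure $\lambda\ge\lambda_0$ with $\lambda(\R)\le5$. Its distribution function is continuous and strictly increasing.

For $n\ge0$ let $X_n$ be the set of points dividing $\R$ into $2^{n+1}$ intervals of equal $\lambda$-measure. These sets increase, and their union is dense in $\R$. Write $X_0=\{x_0\}$. The \emph{generation} $n(x)$ of a point $x$, and of the line $L_x$, is the least $n$ with $x\in X_n$. There are $2^n$ points of generation $n$, and for $n\ge1$ there is one in each component of $\R\setminus X_{n-1}$.

If $n(x)=n\ge1$, let $x^*$ be a point of $X_{n-1}$ nearest to $x$, and put $\Delta_x=|x-x^*|$. We set $\Delta_{x_0}=\infty$. For $n\geq1$ we then have
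\begin{equation}\label{eq:sep}
\lambda_0\big((x-\Delta_x,x+\Delta_x)\big)\le5\cdot2^{-n},\qquad
|x-x'|\ge\Delta_x\quad\text{for }x'\in X_n\setminus\{x\}.
\end{equation}
For $z=x+iy$ with $n(x)\ge1$ define
\[
\hat z=x+i\max(y,\Delta_x),\qquad z^*=x^*+i\max(y,\Delta_x).
\]
The \emph{predecessor} $z^*$ lies on a line of smaller generation. The first part of the next lemma provides our short connections.

\begin{lemma}\label{lma:lengths}
Let $x$ have generation $n$.
\begin{enumerate}[label=(\roman*)]
\item\label{i} If $n\ge1$ and $z\in L_x$, then $\ell\big(\phi([\hat z,z^*])\big)\le C2^{-n/2}$.
\item\label{ii} We have
\[
\int_0^{\Delta_x}y|\phi'(x+iy)|^2\d y\le C2^{-n},\qquad \sup_{y\le\Delta_x}y|\phi'(x+iy)|\le C2^{-n/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\ge\Delta_x$ be the height of $\hat z$. By \ref{F2}, $|\phi'|$ is comparable to $|\phi'(\hat z)|$ on the rectangle $[x-\Delta_x,x+\Delta_x]\times[y,y+\Delta_x]$. The square of the length in \ref{i} is thus at most a constant times the area of the image of this rectangle. Now use \eqref{eq:sep}.

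Again by \ref{F2},
\[
y|\phi'(x+iy)|^2\le C\int_{x-y}^{x+y}|\phi'(s+iy)|^2\d s.
\]
Integrating over $0<y<\Delta_x$ gives the first bound in \ref{ii}, by \eqref{eq:sep} if $n\ge1$ and by $\lambda_0(\R)\le\pi$ if $n=0$. The second bound follows from the first, applied on $[y/2,y]$.
\end{proof}

Next we construct the functions that serve as a partition of unity. Fix $m\ge0$ and list $X_m$ as $x_0,x_1,\dots,x_N$ in order of non-decreasing generation. With $\alpha=1/(6C_0)$, let $b_0=0$ and
\[
t_j=\alpha\,4^{-n(x_j)}\Delta_{x_j},\qquad b_j(z)=\frac{z-x_j}{z-x_j+it_j},\qquad 1\le j\le N.
\]
For $0\le j\le N$ put
\[
B_j=\prod_{l>j}b_l^2,\qquad\beta_j=(1-b_j)^2B_j.
\]

\begin{lemma}\label{lma:partition}
We have $\sum_j|\beta_j|\le1$ in $\Hp$. On the line $L_{x_j}$ we have
\[
|B_j-1|+\sum_{l>j}|\beta_l|\le3\alpha,\qquad
|\beta_j-B_j|+\sum_{l<j}|\beta_l|\le3|b_j|.
\]
Moreover, if $n=n(x_j)$, then
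\begin{equation}\label{eq:bint}
\int_0^{\Delta_{x_j}}|b_j\phi'|(x_j+iy)\d y\le Ca_n,\qquad\text{where }a_n=(n+1)2^{-n/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge1$ and $z\in\Hp$ we have $|z-x_j+it_j|^2\ge|z-x_j|^2+t_j^2$, and so $|b_j|^2+|1-b_j|^2\le1$. Induction on $j$ gives $\sum_{l\le j}|\beta_l|\le|B_j|$. This proves the first claim, and it also gives $\sum_{l<j}|\beta_l|\le|b_j|^2$. Since $|\beta_j-B_j|\le|b_j||2-b_j|\le2|b_j|$, the second inequality on $L_{x_j}$ follows.

If $l>j$, then \eqref{eq:sep} shows that on $L_{x_j}$
\[
|1-b_l|\le t_l/|x_j-x_l|\le\alpha4^{-n(x_l)}.
\]
Hence $\sum_{l>j}|1-b_l|\le\alpha\sum_{n\ge1}2^n4^{-n}=\alpha$. Consequently $|B_j-1|\le2\alpha$ and $\sum_{l>j}|\beta_l|\le\alpha$ on this line.

For $j=0$ estimate \eqref{eq:bint} is trivial. For $j\ge1$ we have $b_j(x_j+iy)=y/(y+t_j)$, so that
\[
\int_0^{\Delta_{x_j}}|b_j|^2\,\frac{\mathrm{d}y}{y}\le\frac12+\log(4^n/\alpha).
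\]
The Cauchy--Schwarz inequality and Lemma \ref{lma:lengths} \ref{ii} finish the proof.
\end{proof}

\section{Approximation}\label{sec:approx}

We keep the notation of Section \ref{sec:decomp}. The following proposition turns bounded data on the lines into a holomorphic function. The important points are that the constants are independent of $G$ and $m$, and that $\sum_na_n<\infty$.

\begin{proposition}\label{prop:holo}
For each $x\in X_m$ let $v_x$ be a measurable function on $L_x$ with $|v_x|\le\epsilon$. Then there is a holomorphic function $h$ on $G$ with $|h^{(k)}|\le C\epsilon$ such that
\begin{equation}\label{eq:holo}
\Big\|T_{\phi(z_2)}h-T_{\phi(z_1)}h-\int_{z_1}^{z_2}v_x(z)\,\kappa_{\phi(z)}\phi'(z)\d z\Big\|\le C\epsilon\,a_{n(x)}
\end{equation}
whenever $x\in X_m$ and $z_1,z_2\in L_x$ have heights at most $\Delta_x$. Any element of $\Pol$ may be added to $h$.
\end{proposition}

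\begin{proof}
Let $S_j$ be the operator of Lemma \ref{lma:line} for the line $L_{x_j}$. For $\mathbf g=(g_0,\dots,g_N)$ in $H^\infty(\Hp)^{N+1}$, with the maximum norm, define on $L_{x_j}$
\[
R_j\mathbf g=(B_j-1)g_j+\sum_{l>j}\beta_lg_l.
\]
By Lemma \ref{lma:partition}, $|R_j\mathbf g|\le3\alpha\|\mathbf g\|$. Since $3\alpha C_0=\frac12$, the contraction principle gives a solution of
\[
g_j=S_j\tilde v_j,\qquad\tilde v_j=v_{x_j}-R_j\mathbf g,\qquad0\le j\le N.
\]
It satisfies $\|\mathbf g\|\le2C_0\epsilon$ and $|\tilde v_j|\le2\epsilon$. Let $g=\sum_j\beta_jg_j$, so that $|g|\le2C_0\epsilon$, and choose $h$ with $h^{(k)}\circ\phi=g$.

Fix $x=x_j$ and let $n=n(x)$. The expression inside the norm in \eqref{eq:holo} equals $\int_{z_1}^{z_2}(g-v_x)\kappa_\phi\phi'\d z$. On $L_x$ we can write $g-v_x=e_1+e_2$, where
\[
e_1=S_j\tilde v_j-\tilde v_j,\qquad e_2=(\beta_j-B_j)g_j+\sum_{l<j}\beta_lg_l.
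\]
By Lemma \ref{lma:partition}, $|e_2|\le C\epsilon|b_j|$. Hence $e_2$ contributes at most $C\epsilon a_n$, by \eqref{eq:bint}.

For $e_1$, let $H(z)=\int_{x+i}^ze_1\phi'\d z$ on $L_x$. By Lemma \ref{lma:line}, $H$ vanishes at every height that is an integer power of $e$. Since $|e_1|\le C\epsilon$, \ref{F2} gives $|H(z)|\le C\epsilon\,y|\phi'(z)|$. Integrating by parts and using Lemma \ref{lma:lengths} \ref{ii}, we obtain
\[
\Big\|\int_{z_1}^{z_2}e_1\kappa_\phi\phi'\d z\Big\|
\le C\epsilon\Big(\sup_{y\le\Delta_x}y|\phi'|+\int_0^{\Delta_x}y|\phi'|^2\d y\Big)\le C\epsilon\,2^{-n/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for general $K$]
Only the sufficiency remains to be shown. Let $\epsilon>0$ and assume \eqref{eq:small}. Choose a neighbourhood $V$ of $K$ as in \ref{F1} such that $|f_k|<\epsilon$ in $V$ and $f$ is $\epsilon$-integrable on all trees in $V$. It suffices to construct $h$ satisfying \eqref{eq:goal} separately on each component $G$ of $V$ that meets $K$. We use the decomposition of $G$ with $\lambda=\lambda_0$.

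The set $\phi^{-1}(K\cap G)$ is compact in $\Hp$. Hence for large $m$ each of its points can be joined to a line $L_x$, $x\in X_m$, by a horizontal segment whose image has length at most $1$. Fix such an $m$. Choose $y_0,y_1>0$ so that $(y_0,y_1)$ contains the heights of all these points and all the numbers $\Delta_x$ with $x\in X_m\setminus X_0$. Define the \emph{stems}
\[
\Sigma_{x_0}=\{x_0+iy:y_0\le y\le y_1\},\qquad
\Sigma_x=\{x+iy:y_0\le y\le\Delta_x\},\quad x\in X_m\setminus X_0.
\]

Start from the top of a stem other than $\Sigma_{x_0}$, and pass to predecessors until another stem is reached. All these moves are horizontal, and the generation decreases at each of them. If the stem reached has generation $n'$, then by Lemma \ref{lma:lengths} \ref{i} the resulting path has an image of length at most $C\sum_{n>n'}2^{-n/2}\le C2^{-n'/2}$. Join each stem to an earlier one by its own copy of this path. Mapping by $\phi$, we obtain a tree in $G$.

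Take a jet on this tree that is $\epsilon$-close to $f$, and let $P$ be the corresponding $\Pol$-valued function. Then $|u_k|\le2\epsilon$. Apply Proposition \ref{prop:holo} with $v_x=u_k$ on $\Sigma_x$ and $v_x=0$ on the rest of $L_x$. Normalize $h$ so that $Th=P$ at one point of $\Sigma_{x_0}$.

By \eqref{eq:ode} and \eqref{eq:holo}, the function $Th-P$ oscillates by at most $C\epsilon a_n$ on a stem of generation $n$. By \eqref{eq:TLip} and \eqref{eq:ode}, it oscillates by at most $C\epsilon2^{-n'/2}$ on a connecting path that ends on a stem of generation $n'$. The route from any stem to $\Sigma_{x_0}$ meets each generation at most once. Thus on all stems
\[
\|Th-P\|\le C\epsilon\sum_n(a_n+2^{-n/2})\le C\epsilon,
\]
and therefore also $\|Th-F\|\le C\epsilon$ on their images.

Finally, every $w\in K\cap G$ is joined to the image of a stem by a path in $G$ of length at most $C$: move horizontally to a line, and then pass to predecessors. By \eqref{eq:TLip} and \eqref{eq:FLip} we get $\|T_wh-F_w\|\le C\epsilon$. As $|h^{(k)}|+|f_k|\le C\epsilon$, this proves \eqref{eq:goal}.
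\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
The necessity is clear. Assume \eqref{path} and let $\epsilon>0$. Since $f_1$ is holomorphic in the interior of $K$, we may assume \eqref{eq:small}. Then $|f_0(b)-f_0(a)|\le\epsilon\,\ell(\gamma)$ for each path $\gamma$ in $K$ from $a$ to $b$.

We use a standard construction from the theory of upper gradients. Let $q$ be the real or the imaginary part of $f_0$, and let $V_n$ be the $1/n$-neighbourhood of $K$. For $w\in V_n$ put
\[
q_n(w)=\inf\{q(a)+\epsilon\,\ell(\gamma):\gamma\text{ is a path in }V_n\text{ from some point }a\text{ to }w\}.
\]
Then $q_n\le q$, and $q_n$ is $\epsilon$-Lipschitz along paths in $V_n$.

We claim that $q_n\ge q-\epsilon$ on $V_n$ for large $n$. If not, then for infinitely many $n$ there is a path $\gamma_n$ in $V_n$ along which $q$ increases by at least $\epsilon\,\ell(\gamma_n)+\epsilon$. These paths have bounded length because $q$ is bounded. By \ref{F5} we obtain a path $\gamma$ in $K$ along which $q$ increases by at least $\epsilon\,\ell(\gamma)+\epsilon$, a contradiction.

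Thus on a neighbourhood $V$ of $K$ we have $|f_1|<\epsilon$ and a function $U$ with $|U-f_0|\le2\epsilon$ that is $2\epsilon$-Lipschitz along paths. On any tree in $V$, the functions $u_0=U\circ\gamma$ and $u_1=u_0'/\gamma'$ form a jet that is $3\epsilon$-close to $f$. The first part of Theorem \ref{thm:main} now applies.
\end{proof}

Suppose next that $K$ is a locally connected continuum with more than one point, and let $\Psi$ be as in \ref{F4}. For $t>1$ let $G_t$ be the inner domain of the analytic Jordan curve $\Psi(\{|\xi|=t\})$. The sets $\overline{G_t}$ decrease to $K$ as $t\downarrow1$. Hyperbolic geodesics of $G_t$, taken with their endpoints on $\partial G_t$, are rectifiable paths. The next proposition therefore completes the proof of Theorem \ref{thm:main}, the case of a single point being trivial.

\begin{proposition}\label{prop:lc}
Assume that $f_k$ is holomorphic in the interior of $K$. Assume also that for every $\eta>0$, if $t$ is close enough to $1$, then $f$ is $\eta$-integrable on all hyperbolic geodesics of $G_t$. Then $f$ is approximable.
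\end{proposition}

\begin{proof}
Let $\epsilon>0$ and assume \eqref{eq:small}. We decompose $G=G_t$, for $t<2$ close to $1$, using $\lambda=\lambda_0+\nu$. Here $\nu$ is normalized arclength on $\{|\xi|=t\}$, transported to $\R$ by $\phi^{-1}\circ\Psi$. Since $\Psi$ is uniformly continuous on $\{1\le|\xi|\le2\}$, there are numbers $\omega_n\le2$, independent of $t$ and tending to $0$, such that $\diam\phi(I)\le\omega_n$ for every component $I$ of $\R\setminus X_n$.

For such $I$, consider the box
\[
\Pi_I=\{x+iy:x\in\overline I,\ 0<y\le|I|\},
\]
where $|I|=\infty$ is allowed. At each point of $\Pi_I$ the harmonic measure of $I$ in $\Hp$ is at least $\frac14$. The two-constants theorem, applied to $\phi-\phi(x')$ with $x'\in I$, gives
\begin{equation}\label{eq:box}
\diam\phi(\Pi_I)\le4\omega_n^{1/4}.
\end{equation}

Let $z=x+iy$ lie on a line of generation greater than $n$, with $x\in I$. Pass to predecessors until a point $z'$ on a line of generation at most $n$ is reached. All the lines used stand over $\overline I$, and all the numbers $\Delta$ used are at most $|I|$. If $y\le|I|$, then $z,z'\in\Pi_I$. If $y>|I|$, then all the moves are horizontal. By \eqref{eq:box} and Lemma \ref{lma:lengths} \ref{i}, in both cases
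\begin{equation}\label{eq:near}
|\phi(z)-\phi(z')|\le r_n:=4\omega_n^{1/4}+C2^{-n/2}.
\end{equation}

We now fix the parameters. Choose $n_0$ so that $\|F_w-F_{w'}\|\le\epsilon$ whenever $w,w'\in\D$ and $|w-w'|\le r_{n_0}$. Let $\eta=\epsilon/(n_0+1)$. Choose $t$ so that $|f_k|<\epsilon$ on $\overline G$ and $f$ is $\eta$-integrable on the geodesics of $G$. By \ref{F3} and \eqref{eq:FLip},
\begin{equation}\label{eq:FG}
\|F_w-F_{w'}\|\le C\epsilon\,\rho_G(w,w')+C\eta,\qquad w,w'\in G.
\end{equation}
Finally choose $m\ge n_0$ so that every point of $K$ is within inner distance $1$ of some $\phi(L_x)$ with $x\in X_m$.

If $n(x)\le n_0$, let $v_x$ be the last component of a jet on the geodesic $\phi(L_x)$ that is $\eta$-close to $f$. If $n(x)>n_0$, let $v_x=0$; up to a summable error, this freezes the Taylor polynomial on the remaining pieces. Then $|v_x|\le2\epsilon$. Let $h$ be given by Proposition \ref{prop:holo}, normalized so that
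\[
E(z)=T_{\phi(z)}h-F_{\phi(z)}
\]
vanishes at one point of $L_{x_0}$.

By \eqref{eq:ode} and \eqref{eq:holo}, we have $\|E\|\le C\epsilon$ on $L_{x_0}$. Let $z$ lie on a line of generation $n$ with $1\le n\le n_0$. We use \eqref{eq:ode} and \eqref{eq:holo} between $z$ and $\hat z$. Between $\hat z$ and $z^*$ we use \eqref{eq:TLip}, \eqref{eq:FG} and Lemma \ref{lma:lengths} \ref{i}. This gives
\[
\|E(z)-E(z^*)\|\le C\epsilon a_n+C\eta.
\]
Summing over generations, we get $\|E\|\le C\epsilon+Cn_0\eta\le C\epsilon$ on all lines of generation at most $n_0$.

If $z$ lies on a line of generation $n$ with $n_0<n\le m$, then $v_x=0$ there, and so $\|T_{\phi(z)}h-T_{\phi(z^*)}h\|\le C\epsilon a_n$. Hence $\|T_{\phi(z)}h-T_{\phi(z')}h\|\le C\epsilon$, where $z'$ is the first iterated predecessor on a line of generation at most $n_0$. By \eqref{eq:near} and the choice of $n_0$, also $\|F_{\phi(z)}-F_{\phi(z')}\|\le\epsilon$. Thus $\|E\|\le C\epsilon$ on all lines $L_x$ with $x\in X_m$. Now \eqref{eq:goal} follows from \eqref{eq:TLip} and \eqref{eq:FG}.
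\end{proof}

\begin{rem}\label{rem:example}
Theorem \ref{thm:one} does not extend to $k=2$. Let $Z\subset[0,1]$ be the middle-thirds Cantor set. Over each gap $I=(a,b)$ of length $3^{-n}$, place a piecewise linear graph $\gamma_I$ from $a$ to $b$ of length $2^{-n}$ and height at most $3^{-n}$. Together with $Z$, these graphs form an arc $K$.

There are $2^{n-1}$ gaps of length $3^{-n}$, so every subarc of $K$ not contained in a single $\gamma_I$ has infinite length. Let $f_0(w)$ be the Cantor function evaluated at $\operatorname{Re}w$. It is constant on each $\gamma_I$, and hence $(f_0,0,0)$ satisfies \eqref{path}.

On the other hand, for a polynomial $p$ we have
\[
p(b)-p(a)=p'(a)(b-a)+\int_{\gamma_I}(b-w)p''(w)\d w,
\]
and $|b-w|\le2\cdot3^{-n}$ on $\gamma_I$. Since $Z$ has measure zero, summing over the gaps gives
\[
|p(1)-p(0)|\le\|p'\|_K+\tfrac12\|p''\|_K.
\]
So $(f_0,0,0)$ is not approximable, although $(f_0,0)$ is.
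\end{rem}

We end with the proofs of the corollaries.

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $f\in D^{(1)}(K)$ and let $\gamma$ be a unit speed path in $K$. At every point the upper limit of the absolute difference quotients of $f\circ\gamma$ is at most $\|f'\|_K$. Hence $f\circ\gamma$ is Lipschitz, and its derivative is $(f'\circ\gamma)\gamma'$ almost everywhere. Thus $(f,f')$ satisfies \eqref{path}, and Theorem \ref{thm:one} applies.
\end{proof}

For Bishop's conjecture we need to know that on long paths moments can be prescribed with small functions.

\begin{lemma}\label{lma:moments}
There is $c=c(k)>0$ with the following property. Let $\gamma$ be a path in $\overline B(a,r)$ from $a$ to $\partial B(a,r)$, all of whose subpaths of diameter at least $cr$ have length at least $\Lambda r$. If $|\mu_l|\le r^{l+1}$ for $0\le l<k$, then there is a function $v$ on $\gamma$ with
\[
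\int_\gamma v\,(w-a)^l\d w=\mu_l\quad(0\le l<k),\qquad|v|\le C/\Lambda,\qquad\int_\gamma|v|\,|\mathrm{d}w|\le Cr.
\]
\end{lemma}

\begin{proof}
We may assume that $a=0$, $r=1$ and $c<1/(2k)$. For $0\le j<k$ let $w_j$ be the first point of $\gamma$ with $|w_j|=j/k$. From $w_j$ until it first leaves $B(w_j,c)$, the path has length at least $\Lambda$. So it has a subpath $\gamma_j$ of length exactly $\Lambda$ in $\overline B(w_j,c)$, and these subpaths are disjoint.

Let $v=s_j\overline{\gamma'}/\Lambda$ on $\gamma_j$, and $v=0$ elsewhere. The moment conditions form a linear system for $(s_j)$ with coefficients $\Lambda^{-1}\int_{\gamma_j}w^l\,|\mathrm{d}w|$. These differ from $w_j^l$ by at most $kc$. As the points $w_j$ are $1/k$-separated, the Vandermonde matrix $(w_j^l)$ has an inverse of norm at most $C$. For small $c$ the system therefore has a solution with $|s_j|\le C$.
\end{proof}

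\begin{proof}[Proof of Corollary \ref{cor:Bishop}]
We first show that $(0,\dots,0,1)$ is approximable. Let $r>0$ be small and $\Lambda$ large. The set $K$ contains no non-constant rectifiable path. By \ref{F5}, it has a neighbourhood $V$ in which every path of diameter at least $cr$ has length at least $\Lambda r$.

Divide a given path $\gamma$ in $V$ into finitely many steps, each ending when the distance from its initial point first equals $r$. The last step may be incomplete, and on it we put $v=0$. On a complete step from $a$ to $a'$, choose $v$ by Lemma \ref{lma:moments} with $\mu_l=-(a'-a)^{l+1}/(l+1)$. Then $\int(1+v)\kappa_w\d w=0$ over this step.

Let $P$ solve \eqref{eq:ode} with $u_k=1+v$ and initial value $0$. It vanishes at the beginning of every step. Within a step, $\int\kappa_w\d w$ depends only on the endpoints and so has norm at most $Cr$, while $\int v\kappa_w\d w$ has norm at most $Cr$ by the lemma. We have obtained a jet with $|u_j|\le Cr$ for $j<k$ and $|u_k-1|\le C/\Lambda$. By Theorem \ref{thm:main}, the tuple $(0,\dots,0,1)$ is approximable.

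Multiply the approximating polynomials by a fixed polynomial $q$. The Leibniz rule shows that $(0,\dots,0,q)$ is approximable. Approximable tuples form a closed linear space, and $K$ has empty interior. By Mergelyan's theorem, $(0,\dots,0,g)$ is therefore approximable for every continuous $g$.

We conclude by induction on $k$, the case $k=0$ being Mergelyan's theorem. Given $f$, choose a polynomial $p$ with $(p,\dots,p^{(k-1)})$ as close as we wish to $(f_0,\dots,f_{k-1})$. Taking $g=f_k-p^{(k)}$, we see that $(p,\dots,p^{(k-1)},f_k)$ is approximable. Hence so is $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Jordan}]
Let $K=\overline\Omega$ and $g\in A^k(\Omega)$, and let $f_j$ be a bounded continuous extension of $g^{(j)}$. We verify the hypothesis of Proposition \ref{prop:lc}. Let $\psi\colon\D\to\Omega$ and $\psi_t\colon\D\to G_t$ be conformal maps with the same normalization at $0$. By \ref{F4}, $\psi_t\to\psi$ uniformly on $\overline\D$ as $t\downarrow1$.

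For $s<1$, a hyperbolic geodesic of $\D$ either misses $\overline B(0,s)$ or meets it in a single, possibly degenerate, subarc. The diameters of its at most two remaining parts tend to $0$ uniformly as $s\to1$. Given $r>0$, we can thus fix $s$ so that the following holds for all $t$ close to $1$. The core $\psi_t(\overline B(0,s))$ lies in $\Omega$, and every geodesic of $G_t$ consists of at most one subarc in the core and at most two parts of diameter at most $r$.

On the subarc in the core take $u_j=g^{(j)}$. On each remaining part take the derivatives of the polynomial
\[
\sum_{j\le k}f_j(a)\frac{(\zeta-a)^j}{j!}.
\]
Here $a$ is the point where this part meets the core, or any of its points if the geodesic misses the core. This defines a jet on the geodesic. By the uniform continuity of the $f_j$, it is $\eta$-close to $f$ once $r$ is small enough. Hence $f$ is approximable, which is the claim.
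\end{proof}

\end{document}
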